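\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{Anomalous scaling for the stochastic GOY and Sabra shell models of turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulations have long indicated that the structure functions of the GOY and Sabra shell models do not scale with Kolmogorov's exponents $\zeta_p=p/3$. We prove this for the standard parameters and an additive white noise which acts on all shells and may decay faster than any power of the wave number. In the inviscid limit, every family of stationary states satisfies $\zeta_p\le 1+(p-1)y<p/3$ for $p\ge14$. Here $y\approx0.281$ is the exponent of the self-similar blow-up of the inviscid model, whose existence and linear stability we take from recent computer-assisted work of Kim. The proof shows that, if the flow were more regular than this bound allows, a pulse would cross the turbulent background with a probability bounded below independently of the viscosity and of the number of shells crossed. The same bound holds for the linear advection model driven by the same noise.
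\end{abstract}

\section{Introduction}

\subsection{Motivation}

A shell model keeps one complex amplitude $u_n$ for each wave number $k_n=k_02^n$. With a random force, the GOY model \cite{Gledzer,YO} and the Sabra model \cite{Sabra} read
\begin{equation}\label{model}
du_n+\big(\nu k_n^2u_n+b_n(u,u)\big)dt=\sigma_n\,d\beta_n,\qquad n\ge1,
\end{equation}
where the quadratic term couples nearby shells and conserves energy. They are studied mainly for their structure functions $S_p(k_n)=\langle|u_n|^p\rangle$. Kolmogorov's 1941 theory predicts that, as $\nu\to0$,
\[
S_p(k_n)\sim k_n^{-\zeta_p},\qquad \zeta_p=p/3 .
\]
Simulations give instead a nonlinear function $\zeta_p$, close to the one measured in three-dimensional turbulence \cite{JPV,Sabra,Biferale,Frisch}. This is called anomalous scaling. To our knowledge, it has not been proved for either model that any exponent differs from Kolmogorov's value. The stationary energy balance (see \cite{BBBF}) gives $\zeta_3\le1$, hence $\zeta_p\le p/3$ for $p\ge3$, but it does not exclude equality.

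Angheluta, Benzi, Biferale, Procaccia and Toschi \cite{ABBPT} proposed to establish the anomaly by comparing \eqref{model} with a linear advection model, through the system
\begin{equation}\label{coupled}
\begin{aligned}
du_n+\big(\nu k_n^2u_n+b_n(u+\lambda w,u)\big)dt&=\sigma_n\,d\beta_n,\\
dw_n+\big(\nu k_n^2w_n+b_n(u+\lambda w,w)\big)dt&=\sigma_n\,d\beta_n' .
\end{aligned}
\end{equation}
Continuity in $\lambda$ on finite time intervals was proved in \cite{BLPT} for deterministic forces. Bessaih, Flandoli and Titi \cite{BFT} proved it for white noise with $\beta'=\beta$, and constructed finite-dimensional random attractors. A Navier--Stokes analogue is treated in \cite{BF}. These results hold at fixed viscosity and do not bound the exponents. Anomalous exponents have been derived rigorously in models built for that purpose \cite{BM,M21}, and perturbatively in a shell model with noise in its interactions \cite{MT,M26}. For the inviscid limit of the stochastic dyadic model, which has a positivity structure that \eqref{model} lacks, see \cite{FGV}.

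Another line of work attributes the anomaly to self-similar pulses which run through a disordered background \cite{GD,DG,DDG,Lvov,M13}. The inviscid unforced models have a blow-up solution which reaches the shell $n$ with amplitude $k_n^{-y}$, $y\approx0.281$, and stays there for a time $k_n^{y-1}$ \cite{DG,M12,CST}. Kim \cite{Kim} recently proved that it exists and is stable. If such pulses occurred at a positive rate in the stationary state, they would contribute $k_n^{-py+y-1}$ to $S_p(k_n)$, which exceeds $k_n^{-p/3}$ for large $p$.

This reasoning has two gaps. First, the stability in \cite{Kim} concerns perturbations for which $\sup_nk_n|u_n|$ is small, whereas this quantity is unbounded in a turbulent state. Second, almost nothing is known about the stationary state. Even if Kolmogorov's bounds are assumed, creating a pulse is a rare event, and conditionally on that event the background could behave atypically and destroy the pulse. The purpose of this paper is to close both gaps.

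\subsection{Content of the paper}

We take the standard parameters of both models. We assume that all $\sigma_n$ are nonzero and that $\log|\sigma_n|=o(n^2)$. An example is $\sigma_n=\exp(-n^{3/2})$, which decays faster than every power of $k_n$. Our main result (Theorem \ref{main} and Corollary \ref{exponents}) is that, for every family of stationary states with $\nu\to0$,
\begin{equation}\label{bound}
\zeta_p\le1+(p-1)y\qquad\text{whenever } p\ge3\ \text{ and }\ 1+(p-1)y<\frac p3 .
\end{equation}
For $y\approx0.281$ this covers all $p\ge14$. So Kolmogorov's scaling is false for these models, and so is any scaling $\zeta_p=hp$ with $h>y$. We assume neither that limits or exponents exist, nor that the invariant measure is unique. The result holds in fact for time averages over a fixed interval, uniformly over all initial distributions.

The proof is by contradiction. If \eqref{bound} fails, a typical solution $u$ is bounded by $Kk_n^{-h}$ for some $h>y$. We build a second solution $u+d$, where $d$ is a pulse confined behind a moving wall. When the pulse is at the shell $n$, the wall is at the shell $(1+\kappa)n$. Behind the wall, $u$ is slow compared with the pulse, which therefore survives. Beyond the wall, the second solution is exactly the typical solution $u$. The wall has to be maintained by a force. The key estimate shows that a force of size $e^{-cn^2}$ suffices. By Girsanov's theorem the noise supplies this force at a cost which depends neither on $\nu$ nor on how far the pulse travels. The use of a control and a change of measure to make two solutions agree on part of the modes comes from ergodic theory \cite{EMS,Hairer}, where it is applied to the low modes at fixed viscosity.

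The result has the following limits. It rests on the computer-assisted theorem of \cite{Kim} and on the computed value of $y$; Section \ref{sec-wave} says exactly what is used. For a fixed force on finitely many shells we obtain only the weaker statement at the end of Theorem \ref{main}. We prove no lower bound on the exponents, and \eqref{bound} is not expected to be sharp \cite{GD,DDG}.

Section 2 contains the functional setting and a maximal inequality. Section 3 recalls the blow-up and proves that it withstands small forces. In Section 4 we construct the pulse, estimate its probability, prove \eqref{bound}, and draw the consequences for \eqref{coupled}.

\section{The stochastic models and their structure functions}

\subsection{Functional setting}

Let $H$ be the real Hilbert space of complex sequences $(u_n)_{n\ge1}$ with $|u|_H^2=\sum|u_n|^2<\infty$. Let $\|u\|_V^2=\sum k_n^2|u_n|^2$ and $(Au)_n=k_n^2u_n$. Sequences are extended by zero to $n\le0$. As in \cite{BFT}, $B(u,v)=(b_n(u,v))_{n\ge1}$ is given for the GOY model by
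\[
b_n(u,v)=ik_n\Big(\tfrac14\bar v_{n-1}\bar u_{n+1}-\tfrac12(\bar u_{n+1}\bar v_{n+2}+\bar v_{n+1}\bar u_{n+2})+\tfrac18\bar u_{n-1}\bar v_{n-2}\Big),
\]
and for the Sabra model, with the standard value $\delta=1/2$ of its parameter, by
\[
b_n(u,v)=\tfrac i2\Big(k_{n+1}(\bar v_{n+1}u_{n+2}+\bar u_{n+1}v_{n+2})-k_n\bar v_{n-1}u_{n+1}+k_{n-1}u_{n-1}v_{n-2}\Big).
\]
In both cases \cite[Lemma 1]{BFT},
\begin{equation}\label{B}
|B(u,v)|_H+|B(v,u)|_H\le C\|u\|_V|v|_H,\qquad \langle B(u,v),v\rangle_H=0 .
\end{equation}

We also use the vorticity $\omega_n=\varsigma k_nu_n$, with $\varsigma=-i/2$ for GOY and $\varsigma=-i$ for Sabra. Then \eqref{model} becomes
\begin{equation}\label{vort}
d\omega_n+\nu k_n^2\omega_n\,dt=\cN(\omega)_n\,dt+\varsigma k_n\sigma_n\,d\beta_n,\qquad n\ge1,
\end{equation}
where, for sequences $X$ indexed by $\mathbb Z$,
\begin{align*}
\cN(X)_n&=2\bar X_{n-1}\bar X_{n-2}+\tfrac12\bar X_{n-1}\bar X_{n+1}-\tfrac14\bar X_{n+1}\bar X_{n+2}&&\text{(GOY)},\\
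\cN(X)_n&=2X_{n-1}X_{n-2}+\tfrac12\bar X_{n-1}X_{n+1}-\tfrac14\bar X_{n+1}X_{n+2}&&\text{(Sabra)}.
\end{align*}
Let $Q$ be the symmetric real bilinear map with $Q(X,X)=\cN(X)$. With the notation $[X]_n=\max_{|l-n|\le2}|X_l|$, we have
\begin{equation}\label{Q}
|Q(X,Y)_n|\le3[X]_n[Y]_n .
\end{equation}

\subsection{Solutions and a maximal inequality}

The real and imaginary parts of the $\beta_n$ are independent standard Brownian motions with respect to a filtration $(\mathcal F_t)$, and $W=(\sigma_n\beta_n)_{n\ge1}$. Our standing assumptions are
\begin{gather}
\sum_nk_n^{2\varepsilon}|\sigma_n|^2<\infty\quad\text{for some }\varepsilon>0,\label{H1}\\
\sigma_n\ne0\ \text{ for all }n,\qquad \lim_{n\to\infty}n^{-2}\log|\sigma_n|=0.\label{H2}
\end{gather}
Under \eqref{H1}, for $\nu>0$ and any $\mathcal F_0$-measurable $u(0)\in H$, equation \eqref{model} has a unique adapted solution with paths in $C([0,T];H)\cap L^2(0,T;V)$ for all $T$. It is a measurable function of $(u(0),W)$; see \cite[Theorem 5]{BFT}. Uniqueness in this class holds path by path, by \eqref{B} and Gronwall's lemma. For the existence of stationary solutions see \cite{BBBF}.

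Given $T>0$ and a solution $u$, we define
\[
S_p(k_n)=\frac1T\int_0^TE|u_n(t)|^p\,dt\in[0,\infty].
\]
For a stationary solution this is the $p$-th moment of $|u_n|$ under the invariant measure.

\begin{lemma}\label{maximal}
Let $p\ge3$, $\zeta\le p/3$ and $T,C_*>0$. There is $C_2$, depending only on these numbers, on $k_0$ and on $\sup|\sigma_n|$, with the following property. If a solution satisfies $S_p(k_n)\le C_*k_n^{-\zeta}$ for $1\le n\le N$, then
\[
E\sup_{T/2\le t\le T}|u_n(t)|^{p-1}\le C_2k_n^{1-\zeta},\qquad 1\le n\le N-2 .
\]
\end{lemma}

\begin{proof}
Choose $s\in[0,T/2]$ with $E|u_n(s)|^p\le2C_*k_n^{-\zeta}$. Apply It\^o's formula to $|u_n|^{p-1}$, drop the viscous term, and use $|b_n(u,u)|\le Ck_n[u]_n^2$. For $s\le t\le T$ we get
\[
|u_n(t)|^{p-1}\le|u_n(s)|^{p-1}+C\int_0^T\big(k_n[u]_n^p+|u_n|^{p-3}\big)dt'+\mathcal M_t,
\]
where $\mathcal M$ is a local martingale with $\mathcal M_s=0$ and $d\langle\mathcal M\rangle\le C|u_n|^{2p-4}dt$. Stop at the first time $t\ge s$ at which $|u_n|\ge L$. Up to that time, the Burkholder--Davis--Gundy and Young inequalities give
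\[
E\sup|\mathcal M|\le\tfrac12E\sup|u_n|^{p-1}+CE\int_0^T|u_n|^{p-3}dt ,
\]
and the first term on the right is finite. We absorb it and let $L\to\infty$. By H\"older's inequality,
\[
E\sup_{s\le t\le T}|u_n|^{p-1}\le C\big(k_n^{-\zeta+\zeta/p}+k_n^{1-\zeta}+k_n^{-\zeta+3\zeta/p}\big).
\]
Since $3\zeta/p\le1$, the claim follows.
\end{proof}

\section{The self-similar blow-up}\label{sec-wave}

\subsection{The basic set-up}

Let $\|\cdot\|$ be the norm of $\ell^\infty=\ell^\infty(\mathbb Z;\mathbb C)$, viewed as a real Banach space. The equation $X'=\cN(X)$ defines a smooth local flow $\Psi_t$ on $\ell^\infty$, and $\Psi_t(aX)=a\Psi_{at}(X)$ for $a>0$. The map $\cN$ commutes with the shift $(RX)_n=X_{n-1}$. It also commutes with the isometries $(e^{i\theta}X)_n=e^{i\theta_n}X_n$ for $\theta\in\Theta$, where
\begin{align*}
\Theta&=\{\theta\in\mathbb R^{\mathbb Z}:\ \theta_n+\theta_{n+1}+\theta_{n+2}=0\text{ for all }n\}&&\text{(GOY)},\\
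\Theta&=\{(a\phi^n)_{n\in\mathbb Z}:\ a\in\mathbb R\},\quad \phi=(1+\sqrt5)/2&&\text{(Sabra)}.
\end{align*}
The space $\Theta$ is finite-dimensional and shift invariant.

\begin{theorem}[Kim \cite{Kim}]\label{kim}
There are $r>1$ and a nonzero real sequence $Z\in\ell^1(\mathbb Z)$ such that the following holds for both models.

(i) The solution $Z(t)=\Psi_tZ$ exists for $0\le t<1$, is continuous in $\ell^1$, and satisfies $Z(1-1/r)=rRZ$. As $n\to+\infty$, $Z_n$ decays faster than every exponential.

(ii) Let $M$ be the derivative at $Z$ of the map $F=r^{-1}R^{-1}\Psi_{1-1/r}$ on $\ell^\infty$. Let $\Pi$ be a bounded projection onto the space of symmetry modes
\[
\mathcal S=\operatorname{span}\{Z,\cN(Z)\}+\{i\theta Z:\ \theta\in\Theta\}.
\]
Then $\|(I-\Pi)M^m\|\to0$ as $m\to\infty$.
\end{theorem}

Part (i) is \cite[Theorem 2.1]{Kim} written in the original time, with $\log r$ the relative period of the travelling wave. Part (ii) is the contraction estimate proved there for a power of the modulated operator $(I-\Pi)M|_{\ker\Pi}$; see \cite[Section 1.3]{Kim}. The two formulations are equivalent, and independent of the choice of $\Pi$, because $M\mathcal S\subset\mathcal S$. Indeed, differentiating the symmetries gives
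\[
M\cN(Z)=r\cN(Z),\qquad MZ=Z+(r-1)\cN(Z),\qquad M(i\theta Z)=i(R^{-1}\theta)Z .
\]
The Sabra model has a second phase symmetry, $\theta_n=(-1/\phi)^n$. Its multiplier has modulus less than one, so it need not be included in $\mathcal S$. After a shift of indices we may assume that $|Z_0|=\|Z\|$.

We define the exponent $y$ by
\[
r=2^{1-y}.
\]

\begin{remark}
The period $\log r$ is one of the unknowns of the fixed point problem which is solved in \cite{Kim}, by interval arithmetic, near the numerically computed wave. For this wave $y=0.281$ to three digits \cite{DG,M12,CST}. We quote this value and have not recomputed it. Our proofs do not use it. It serves only to check the condition $1+(p-1)y<p/3$, which holds for all large $p$ if $y<1/3$, and for all $p\ge14$ if $y<0.282$.
\end{remark}

\subsection{Stability under a small force}

Fix $m\ge1$ with $\|(I-\Pi)M^m\|\le1/4$, and put
\[
\tau=1-r^{-m},\qquad\tau'=\frac{1+\tau}2,\qquad\bar z=1+\sup_{0\le s\le\tau'}\|Z(s)\| .
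\]
By scaling, $F^m=r^{-m}R^{-m}\Psi_\tau$ near $Z$. Choose bounded linear maps $\xi\mapsto(\alpha,\eta,\theta)\in\mathbb R\times\mathbb R\times\Theta$ on $\ell^\infty$ such that
\begin{equation}\label{modulation}
\Pi M^m\xi=\alpha Z-r^m\eta\,\cN(Z)+i\theta Z .
\end{equation}
The next lemma is a forced version of the modulation argument of \cite{Kim}. It will matter that $\alpha,\eta,\theta$ depend only on the initial perturbation $\xi$, and not on the force.

\begin{lemma}\label{step}
There are $C_0\ge1$ and $\rho_0>0$, with $C_0\rho_0\le1/2$, such that the following holds for $0<\rho\le\rho_0$ and $\|\xi\|\le\rho$. We have $|\alpha|\le C_0\rho$ and $0<\tau+\eta\le\tau'$. Let $X$ solve
\[
X'=\cN(X)+f,\qquad X(0)=Z+\xi,
\]
in $\ell^\infty$ on $[0,s_1]$, with $s_1\le\tau+\eta$. Suppose that $\|f(s)\|\le\rho^{3/2}$ at every time $s$ at which
\begin{equation}\label{close}
\|X(s)-Z(s)\|\le C_0\rho .
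\end{equation}
Then \eqref{close} holds on all of $[0,s_1]$. If $s_1=\tau+\eta$, then
\[
X(\tau+\eta)=(1+\alpha)\,r^mR^me^{i\theta}(Z+\xi')\qquad\text{with }\|\xi'\|\le\rho .
\]
\end{lemma}

\begin{proof}
The bounds on $\alpha$ and $\eta$ hold by linearity, if $C_0$ is large and $\rho_0$ is small. By \eqref{Q}, $\cN$ is $6\bar z$-Lipschitz on the ball of radius $\bar z$. Take $C_0\ge3e^{6\bar z}$. As long as \eqref{close} holds, Gronwall's lemma gives
\[
\|X(s)-Z(s)\|\le e^{6\bar z}(\rho+\rho^{3/2})<C_0\rho .
\]
By continuity, \eqref{close} holds throughout. The same applies to the unforced solution, and Gronwall's lemma also gives $\|X(s)-\Psi_s(Z+\xi)\|\le e^{6\bar z}\rho^{3/2}$.

Taylor's formula for the flow at $(\tau,Z)$ and \eqref{modulation} now yield
\begin{align*}
r^{-m}R^{-m}X(\tau+\eta)&=Z+M^m\xi+r^m\eta\,\cN(Z)+O(\rho^{3/2})\\
&=(1+\alpha+i\theta)Z+(I-\Pi)M^m\xi+O(\rho^{3/2}).
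\end{align*}
We have $|\theta_n|\le C\rho\max(1,\phi^n)$ and $\sup_n\max(1,\phi^{2n})|Z_n|<\infty$. Hence $(1+\alpha+i\theta)Z=(1+\alpha)e^{i\theta}Z+O(\rho^2)$ in $\ell^\infty$. Since $e^{i\theta}$ is an isometry,
\[
\|\xi'\|\le(1+\alpha)^{-1}\big(\rho/4+O(\rho^{3/2})\big)\le\rho
\]
if $\rho_0$ is small.
\end{proof}

\section{Application to the stochastic shell models}

\subsection{A pulse in a rough background}

The following deterministic statement is the core of the paper. The path $Y$ stands for the vorticity of the background. Its size is allowed to grow exponentially with $n$, and no equation is imposed on it.

\begin{proposition}\label{pulse}
Let $1<\gamma<r_1<r$ and $K,T>0$. There are $c_1,C_1>0$ and an infinite set $\mathcal I$ of integers $n_*\ge4$ with the following property. Let $n_*\in\mathcal I$ and $0<\nu\le k_{3n_*}^{-2}$. Let $Y=(Y_n)_{1\le n\le3n_*}$ be a continuous path on $[0,T]$ with
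\[
|Y_n(t)|\le K\gamma^n .
\]
Then there are a time $t_*\le T$, a Lipschitz path $D$ on $[0,t_*]$ supported in the shells $1\le n\le2n_*$, with $D(0)=0$, and a force $G$ on $[0,T]$, such that:

(a) for $n\ge1$ and almost every $t\le t_*$,
\[
D_n'+\nu k_n^2D_n=\cN(Y+D)_n-\cN(Y)_n+G_n ;
\]

(b) $|G_n(t)|\le C_1e^{-c_1n^2}$ for all $n$ and $t$, and $G_n=0$ for $n>3n_*$;

(c) $|D_{n_*}(t_*)|\ge\frac12\|Z\|\,r_1^{n_*}$;

(d) $G(t)$ is a Borel function of $(t,Y)$ and depends only on $Y|_{[0,t]}$.
\end{proposition}

Note that $\cN(Y+D)-\cN(Y)=\cN(D)+2Q(Y,D)$ involves only the components $Y_n$ with $n\le2n_*+4\le3n_*$.

\medskip
\begin{proof}
\textbf{Step 1} (choice of the constants). Choose $\kappa\in(0,1]$ with
\[
\vartheta:=\gamma^{1+\kappa}/r_1<1 .
\]
Fix $\rho\le\rho_0$ so small that
\begin{equation}\label{rho}
r_1^m\le(1-C_0\rho)r^m,\quad \rho\le\tfrac12\|Z\|,\quad 12C_0^2\rho^2\le\rho^{3/2},\quad 28C_0\rho\le\log2 .
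\end{equation}
By continuity in $\ell^1$, there is $\ell_0\ge3$ such that
\begin{equation}\label{tails}
|Z_\ell(s)|\le\rho\qquad\text{for }|\ell|\ge\ell_0-2,\quad 0\le s\le\tau'.
\end{equation}
Let $n_0$ be a large integer, and set
\[
n_j=n_0+mj,\qquad J_j=\lfloor(1+\kappa)n_j\rfloor,\qquad\mathcal I=\{n_j:\ j\ge1\}.
\]
During the $j$-th stage the pulse will be near the shell $n_j$, and the wall at the shell $J_j\le 2n_j$. We require
\begin{equation}\label{n0}
\kappa n_0\ge2\ell_0,\qquad \bar z(1+6K\gamma^4)\vartheta^{n_0}\le\rho^{3/2},\qquad\sum_{j\ge0}r_1^{-n_j}\le\frac T2 ,
\end{equation}
and we shall increase $n_0$ once more in Step 5. Constants denoted by $C$ or $c$ do not depend on $n_0$, $j$, $n_*$, $\nu$ or $Y$.

\textbf{Step 2} (creation of the pulse). Let $D^0_n=r_1^{n_0}Z_{n-n_0}$ for $|n-n_0|<\ell_0$, and $D^0_n=0$ otherwise. Put $t_0=T/2$ and $D(t)=(t/t_0)D^0$ on $[0,t_0]$, and define $G$ on $[0,t_0)$ by (a). This force vanishes for $n>n_0+\ell_0+1$, and it is bounded independently of $n_*$, $\nu$ and $Y$. So it satisfies (b) for any $c_1$, if $C_1$ is large enough.

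\textbf{Step 3} (propagation). We construct inductively times $t_j$ such that $D(t_j)$ is supported in $[1,J_j]$ and
\begin{equation}\label{induction}
D(t_j)=a_jR^{n_j}e^{i\theta^j}(Z+\xi^j),\qquad\|\xi^j\|\le\rho,\qquad r_1^{n_j}\le a_j\le(2r)^{n_j},
\end{equation}
with $\theta^j\in\Theta$. By \eqref{tails} and \eqref{n0}, this holds for $j=0$ with $a_0=r_1^{n_0}$ and $\theta^0=0$. Suppose that it holds for some $j$ with $n_j<n_*$. Let $(\alpha,\eta,\theta)$ be associated with $\xi^j$ by \eqref{modulation}, and set
\[
t_{j+1}=t_j+(\tau+\eta)/a_j .
\]
Then $t_{j+1}-t_j\le1/a_j$, so $t_{j+1}\le T$ by \eqref{n0}. On $[t_j,t_{j+1}]$ let $D$ solve the finite system
\begin{equation}\label{truncated}
D_n'+\nu k_n^2D_n=\cN(D)_n+2Q(Y,D)_n,\qquad1\le n\le J_j,
\end{equation}
with $D_n=0$ for all other $n$. Thus (a) holds on $[t_j,t_{j+1})$ with
\begin{equation}\label{wall}
G_n=-\cN(D)_n-2Q(Y,D)_n\qquad\text{for }n=J_j+1,\ J_j+2,
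\end{equation}
and $G_n=0$ otherwise. Behind the wall the background is small compared with $a_j$. Indeed, by \eqref{n0} and \eqref{induction},
\begin{equation}\label{slow}
\frac{1+6[Y]_n}{a_j}\le(1+6K\gamma^4)\vartheta^{n_j}\le\frac{\rho^{3/2}}{\bar z}\qquad\text{for }n\le J_j+2 .
\end{equation}

Consider $X(s)=a_j^{-1}e^{-i\theta^j}R^{-n_j}D(t_j+s/a_j)$ and $f=X'-\cN(X)$. Let $s$ be a time at which \eqref{close} holds, so that $\|X(s)\|\le\bar z$. Write $n=n_j+\ell$. If $1\le n\le J_j$, then \eqref{Q}, \eqref{truncated} and \eqref{slow} give
\[
|f_\ell|\le a_j^{-1}\big(\nu k_n^2+6[Y]_n\big)\bar z\le\rho^{3/2}.
\]
For all other $n$ we have $|\ell|\ge\ell_0$ and $f_\ell=-\cN(X)_\ell$. By \eqref{close} and \eqref{tails}, $[X]_\ell\le2C_0\rho$. Hence $|f_\ell|\le12C_0^2\rho^2\le\rho^{3/2}$.

Lemma \ref{step} therefore applies. It shows that the solution of \eqref{truncated} exists up to $t_{j+1}$, and that \eqref{induction} holds for $j+1$ with
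\[
a_{j+1}=(1+\alpha)r^ma_j,\qquad\theta^{j+1}=R^{-m}\theta^j+\theta .
\]
The bounds on $a_{j+1}$ follow from $r_1^m\le(1+\alpha)r^m\le(2r)^m$. Moreover, on $[t_j,t_{j+1}]$,
\begin{equation}\label{size}
\|D\|\le\bar za_j,\qquad[D]_n\le2C_0\rho\,a_j\quad\text{for }n\ge n_j+\ell_0 .
\end{equation}

We stop at the time $t_*=t_j$ with $n_j=n_*$, and set $G=0$ from then on. Property (c) follows from \eqref{induction}, since $|Z_0|=\|Z\|\ge2\rho$. Property (d) holds because $t_{j+1}$ and the data of \eqref{truncated} are Borel functions of $Y|_{[0,t_j]}$. It remains to prove (b) for the force \eqref{wall}.

\textbf{Step 4} (exponential decay ahead of the pulse). By Duhamel's formula and \eqref{Q}, for $t\in[t_j,t_{j+1}]$ and $1\le n\le J_j$,
\begin{equation}\label{duhamel}
|D_n(t)|\le|D_n(t_j)|+\int_{t_j}^t\big(3[D]_n+6[Y]_n\big)[D]_n\,dt' .
\end{equation}
Define
\[
\mathcal E_j(t)=\max\Big\{1,\ \sup_{n\ge n_j+\ell_0}2^{\,n-n_j-\ell_0}|D_n(t)|/a_j\Big\}.
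\]
For $n_j+\ell_0\le n\le J_j$, \eqref{slow} and \eqref{size} give
\[
3[D]_n+6[Y]_n\le7C_0\rho\,a_j,\qquad 2^{\,n-n_j-\ell_0}[D]_n\le4a_j\mathcal E_j .
\]
In the second inequality, \eqref{size} takes care of the two shells just below $n_j+\ell_0$. Hence
\[
\mathcal E_j(t)\le\mathcal E_j(t_j)+28C_0\rho\,a_j\int_{t_j}^t\mathcal E_j\,dt',
\]
and \eqref{rho} implies $\mathcal E_j(t)\le2\mathcal E_j(t_j)$ on $[t_j,t_{j+1}]$. We also have $\mathcal E_0(t_0)=1$ and, since $a_{j+1}\ge a_j$,
\[
\mathcal E_{j+1}(t_{j+1})\le\max\{1,2^{-m}\mathcal E_j(t_{j+1})\}.
\]
By induction, $\mathcal E_j(t_j)=1$ for every $j$. Together with \eqref{size}, this gives
\begin{equation}\label{expdecay}
[D]_n\le Ca_j2^{\,n_j-n}\qquad\text{on }[t_j,t_{j+1}],\text{ for all }n .
\end{equation}

\textbf{Step 5} (the force at the wall). Fix $j$ with $n_j<n_*$, and let
\[
\Delta_n=\sup\{|D_l(t)|:\ l\ge n,\ t_0\le t\le t_{j+1}\}.
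\]
By \eqref{size}, $\Delta_n\le\bar za_j$. Let $n\ge(1+\kappa/2)n_j$. Then $n\ge n_0+\ell_0$, so $D_n(t_0)=0$. The component $D_n$ changes only during the stages $i$ with $J_i\ge n$, and for these stages $n_i\ge n/2\ge n_j/2$. The stage $i$ lasts at most $1/a_i$. Summing \eqref{duhamel} over these stages, and using \eqref{expdecay} and the first inequality in \eqref{slow}, we get for $t\le t_{j+1}$
\[
|D_n(t)|\le C\Delta_{n-2}\sum_{i\le j,\ J_i\ge n}\big(2^{\,n_i-n}+\vartheta^{n_i}\big)\le C\big(2^{-\kappa n_j/2}+\vartheta^{n_j/2}\big)\Delta_{n-2}.
\]
Put $c=\frac14\min\{\kappa\log2,\log(1/\vartheta)\}$. If $n_0$ is large enough, then for all $j$
\[
\Delta_n\le e^{-cn_j}\Delta_{n-2}\qquad\text{whenever }n\ge(1+\kappa/2)n_j .
\]
We apply this with $n=J_j-1,J_j-3,\dots$. The number of admissible values is at least $\kappa n_j/4-1$, which exceeds $\kappa n_j/5$ for large $n_0$. Therefore
\[
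\Delta_{J_j-1}\le\bar za_j\,e^{-c\kappa n_j^2/5}.
\]
For $n=J_j+1$ and $n=J_j+2$ we have $[D]_n\le\Delta_{J_j-1}$. By \eqref{wall}, \eqref{slow} and \eqref{size}, on $[t_j,t_{j+1})$,
\[
|G_n|\le(3\bar z+1)a_j\Delta_{J_j-1}\le C(2r)^{2n_j}e^{-c\kappa n_j^2/5}.
\]
Since $n\le3n_j$, this proves (b) with $c_1=c\kappa/50$.
\end{proof}

\subsection{The probability of a pulse}

\begin{proposition}\label{probability}
Assume \eqref{H1} and \eqref{H2}. Let $y<y_1<h<1$ and $K,T>0$. There are $c_2,\pi_0>0$ and an infinite set $\mathcal I\subset\mathbb N$ such that, for $n_*\in\mathcal I$, $0<\nu\le k_{3n_*}^{-2}$ and every solution $u$ of \eqref{model},
\[
P\Big(\sup_{0\le t\le T}|u_{n_*}(t)|\ge c_2k_{n_*}^{-y_1}\Big)\ge\pi_0\,P(\mathcal G)^2,
\]
where
\[
\mathcal G=\big\{|u_n(t)|\le Kk_n^{-h}\text{ for all }0\le t\le T,\ 1\le n\le3n_*\big\}.
\]
The inequality remains true, with the same constants, if any of the $\sigma_n$ with $n>3n_*$ are replaced by zero.
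\end{proposition}

\begin{proof}
\textbf{Step 1} (the control). Put $\gamma=2^{1-h}$, $r_1=2^{1-y_1}$ and $K'=|\varsigma|Kk_0^{1-h}$. Apply Proposition \ref{pulse} with $K'$ in place of $K$. After removing finitely many elements from $\mathcal I$, we may assume that $K'\gamma^{n_*}\le\frac14\|Z\|r_1^{n_*}$.

Let $\omega$ be the vorticity of $u$. For $n\le3n_*$, let $Y_n(t)$ be the nearest point to $\omega_n(t)$ in the closed disc of radius $K'\gamma^n$ centred at zero. Then $Y$ is continuous and adapted, and $Y_n=\omega_n$ on $\mathcal G$. Let $t_*$, $D$ and $G$ be given by Proposition \ref{pulse} for this path, and set
\[
g_n=\frac{G_n}{\varsigma k_n\sigma_n}\quad(n\le3n_*),\qquad g_n=0\quad(n>3n_*).
\]
By (d), $g$ is progressively measurable. By (b) and \eqref{H2},
\[
\int_0^T\sum_n|g_n|^2dt\le\Lambda:=TC_1^2\sum_{n\ge1}\frac{e^{-2c_1n^2}}{|\varsigma k_n\sigma_n|^2}<\infty .
\]
The number $\Lambda$ is deterministic and does not depend on $n_*$, $\nu$ or $u$.

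\textbf{Step 2} (change of measure). Let $\tilde\beta_n(t)=\beta_n(t)+\int_0^tg_n\,ds$, and define $\tilde P$ by
\[
\frac{d\tilde P}{dP}=\exp\Big(-\operatorname{Re}\sum_n\int_0^T\bar g_n\,d\beta_n-\frac12\int_0^T\sum_n|g_n|^2dt\Big).
\]
By Girsanov's theorem, $(u(0),\tilde\beta)$ has under $\tilde P$ the same law on $[0,T]$ as $(u(0),\beta)$ has under $P$. Let $\tilde u$ be the solution of \eqref{model} driven by $\tilde\beta$, with $\tilde u(0)=u(0)$. Its law under $\tilde P$ is the law of $u$ under $P$. Moreover, $dP/d\tilde P$ is the product of an exponential $P$-martingale and $\exp\int_0^T\sum|g_n|^2dt$, so $E[dP/d\tilde P]\le e^\Lambda$. By the Cauchy--Schwarz inequality, every Borel set $\mathcal A$ of paths satisfies
\begin{equation}\label{CS}
P(\tilde u\in\mathcal A)^2\le e^\Lambda\,\tilde P(\tilde u\in\mathcal A)=e^\Lambda P(u\in\mathcal A).
\end{equation}

\textbf{Step 3} (identification of $\tilde u$). On $\mathcal G$, property (a) says that $\omega+D$ solves \eqref{vort} on $[0,t_*]$, with $\tilde\beta$ in place of $\beta$ and with initial value $\omega(0)$. Since $D$ has finitely many components, the corresponding velocity lies in $C([0,t_*];H)\cap L^2(0,t_*;V)$. By pathwise uniqueness it equals $\tilde u$. Thus, almost surely on $\mathcal G$, (c) gives
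\[
|\varsigma k_{n_*}\tilde u_{n_*}(t_*)|\ge\tfrac12\|Z\|r_1^{n_*}-K'\gamma^{n_*}\ge\tfrac14\|Z\|r_1^{n_*}.
\]
This means that $|\tilde u_{n_*}(t_*)|\ge c_2k_{n_*}^{-y_1}$ for a constant $c_2>0$. The claim follows from \eqref{CS}, with $\pi_0=e^{-\Lambda}$. The coefficients $\sigma_n$ with $n>3n_*$ were never inverted, which gives the last assertion.
\end{proof}

\subsection{Anomalous scaling}

\begin{theorem}\label{main}
Consider the GOY or the Sabra model, and assume \eqref{H1} and \eqref{H2}. Let $T>0$, let $p\ge3$ satisfy $1+(p-1)y<p/3$, and let
\[
\zeta>1+(p-1)y .
\]
For every $C_*>0$ there is an integer $N$ such that, for every $0<\nu\le k_N^{-2}$ and every solution of \eqref{model}, stationary or not,
\[
\max_{1\le n\le N}k_n^{\zeta}\,S_p(k_n)>C_* .
\]
The same $N$ works if $\sigma_n$ is replaced by zero for all $n>N$.
\end{theorem}

\begin{proof}
Since $k_n\ge k_1$, we may decrease $\zeta$, at the price of changing $C_*$. So assume that $\zeta\le p/3$. Put $h_1=(\zeta-1)/(p-1)$. Then $y<h_1<1/3$, and we choose
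\[
y<y_1<h<h_1 .
\]
Let $C_2$ be the constant of Lemma \ref{maximal}. Choose $K$ so large that
\[
C_2K^{1-p}\sum_{n\ge1}k_n^{-(p-1)(h_1-h)}\le\frac12 .
\]
Let $c_2$, $\pi_0$ and $\mathcal I$ be given by Proposition \ref{probability}, for this $K$ and the time $T/2$. Since $y_1<h_1$, there is $n_*\in\mathcal I$ with
\begin{equation}\label{choice}
\frac{\pi_0}4\,c_2^{\,p-1}k_{n_*}^{-(p-1)y_1}>C_2k_{n_*}^{-(p-1)h_1}.
\end{equation}
Set $N=3n_*+2$.

Suppose that $\nu\le k_N^{-2}$ and that some solution satisfies $S_p(k_n)\le C_*k_n^{-\zeta}$ for all $n\le N$. By Lemma \ref{maximal},
\begin{equation}\label{upper}
E\sup_{T/2\le t\le T}|u_n(t)|^{p-1}\le C_2k_n^{-(p-1)h_1},\qquad n\le3n_* .
\end{equation}
By Markov's inequality and the choice of $K$, with probability at least $1/2$ we have $|u_n(t)|\le Kk_n^{-h}$ for all $t\in[T/2,T]$ and $n\le3n_*$. Proposition \ref{probability}, applied to the solution $u(T/2+\cdot)$, then gives
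\[
E\sup_{T/2\le t\le T}|u_{n_*}(t)|^{p-1}\ge\frac{\pi_0}4\,c_2^{\,p-1}k_{n_*}^{-(p-1)y_1}.
\]
In view of \eqref{choice}, this contradicts \eqref{upper}. Both Lemma \ref{maximal} and Proposition \ref{probability} keep their constants when the noise is removed from the shells $n>N$.
\end{proof}

The integer $N$ does not depend on $\nu$. Hence the theorem concerns the inertial range, and is not an effect of the dissipative scales.

To pass to exponents, let $\nu_j\to0$ and let $u^j$ be solutions with viscosity $\nu_j$, for instance stationary ones. Denote their structure functions by $S_p^j$, and define
\[
\bar S_p(k_n)=\limsup_{j\to\infty}S_p^j(k_n),\qquad
\zeta_p=\sup\Big\{\zeta:\ \sup_{n\ge1}k_n^\zeta\,\bar S_p(k_n)<\infty\Big\},
\]
with $\sup\emptyset=-\infty$. If the $\bar S_p(k_n)$ are finite and $-\log\bar S_p(k_n)/\log k_n$ converges, then its limit is $\zeta_p$.

\begin{corollary}\label{exponents}
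Assume \eqref{H1} and \eqref{H2}. For every such family, and every $p\ge3$ with $1+(p-1)y<p/3$,
\[
\zeta_p\le1+(p-1)y<p/3 .
\]
\end{corollary}

\begin{proof}
Otherwise there are $\zeta>1+(p-1)y$ and $C_*$ with $k_n^\zeta\bar S_p(k_n)<C_*$ for all $n$. Let $N$ be given by Theorem \ref{main}. For large $j$ we have $\nu_j\le k_N^{-2}$ and $k_n^\zeta S_p^j(k_n)<C_*$ for all $n\le N$, a contradiction.
\end{proof}

Since $y<1/3$, it follows that $\limsup_{p\to\infty}\zeta_p/p\le y$. In particular, if $\zeta_3=1$, as is universally observed, then $\zeta_p$ is not proportional to $p$. In that case, for $p$ as in the corollary, no inequality $\bar S_p(k_n)\le C\bar S_3(k_n)^{p/3}$ can hold uniformly in $n$.

\subsection{The linear advection model}

We return to \eqref{coupled}. In \cite{BFT} the two equations carry the same noise, while in \cite{ABBPT} the two forces are independent. The argument for (i) below is familiar from the comparison of active and passive scalars \cite{CCMV}. The change of variables in (ii) is a variant of the one in \cite{ABBPT}.

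\begin{corollary}
Assume \eqref{H1} and \eqref{H2}, and consider stationary solutions $(u,w)$ of \eqref{coupled} with $\nu_j\to0$. Suppose that either

(i) $\beta'=\beta$ and $\lambda\ne-1$, which includes the linear model $\lambda=0$; or

(ii) $\beta'$ is an independent copy of $\beta$ and $\lambda\ne0$.

\noindent Then $u$ and $w$ have the same exponents $\zeta_p$ for all $p\ge1$, and these exponents satisfy \eqref{bound}.
\end{corollary}

\begin{proof}
Put $q=u+\lambda w$. By \eqref{B}, every solution of
\begin{equation}\label{homogeneous}
v'+\nu Av+B(q,v)=0
\end{equation}
satisfies $|v(t)|_H\le e^{-\nu k_1^2t}|v(0)|_H$.

(i) The difference $u-w$ solves \eqref{homogeneous} and is stationary, so it vanishes. Therefore
\[
du+\big(\nu Au+(1+\lambda)B(u,u)\big)dt=dW .
\]
If $a$ is the real cube root of $1+\lambda$, then $a\,u(t/a^2)$ is a stationary solution of \eqref{model} with viscosity $\nu/a^2$ and the same $\sigma_n$. Corollary \ref{exponents} applies to it.

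(ii) Put $W'=(\sigma_n\beta'_n)_{n\ge1}$ and $z=w-\lambda u$. The Wiener processes $W+\lambda W'$ and $W'-\lambda W$ are independent. The process $q$ solves \eqref{model} driven by the first one, whose coefficients $\sqrt{1+\lambda^2}\,\sigma_n$ satisfy \eqref{H1} and \eqref{H2}. The process $z$ solves
\[
dz+\big(\nu Az+B(q,z)\big)dt=d(W'-\lambda W).
\]
Let $z^0$ be the solution of this linear equation with $z^0(0)=0$. It is an odd function of the noise $W'-\lambda W$, which is independent of $q$. So $(q(t),z^0(t))$ and $(q(t),-z^0(t))$ have the same law. The difference $z-z^0$ solves \eqref{homogeneous} and tends to zero. Hence the stationary law of $(q,z)$ is invariant under $z\mapsto-z$.

By the triangle inequality in $L^p(P)$, it follows that for real $a,b$
\[
\max\{\|aq_n\|_p,\|bz_n\|_p\}\le\|aq_n+bz_n\|_p\le\|aq_n\|_p+\|bz_n\|_p .
\]
Now $(1+\lambda^2)u=q-\lambda z$ and $(1+\lambda^2)w=\lambda q+z$. Thus $\|u_n\|_p$ and $\|w_n\|_p$ are both comparable to $\|q_n\|_p+\|z_n\|_p$, with constants depending only on $\lambda$. So $u$ and $w$ have equal exponents, and these are at most those of $q$, to which Corollary \ref{exponents} applies.
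\end{proof}

For independent forces and $\lambda=0$, the equality of the exponents of $u$ and $w$ remains open.

\begin{thebibliography}{99}
\small

\bibitem{ABBPT} L. Angheluta, R. Benzi, L. Biferale, I. Procaccia, F. Toschi, Anomalous scaling exponents in nonlinear models of turbulence, \emph{Phys. Rev. Lett.} 97 (2006), 160601.

\bibitem{BBBF} D. Barbato, M. Barsanti, H. Bessaih, F. Flandoli, Some rigorous results on a stochastic GOY model, \emph{J. Stat. Phys.} 125 (2006), 677--716.

\bibitem{BLPT} R. Benzi, B. Levant, I. Procaccia, E. S. Titi, Statistical properties of nonlinear shell models of turbulence from linear advection models: rigorous results, \emph{Nonlinearity} 20 (2007), 1431--1441.

\bibitem{BF} H. Bessaih, B. Ferrario, Statistical properties of stochastic 2D Navier--Stokes equations from linear models, arXiv:1206.4140.

\bibitem{BFT} H. Bessaih, F. Flandoli, E. S. Titi, Stochastic attractors for shell phenomenological models of turbulence, arXiv:0910.4701.

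\bibitem{BM} L. A. Bianchi, F. Morandin, Structure function and fractal dissipation for an intermittent inviscid dyadic model, \emph{Comm. Math. Phys.} 356 (2017), 231--260.

\bibitem{Biferale} L. Biferale, Shell models of energy cascade in turbulence, \emph{Annu. Rev. Fluid Mech.} 35 (2003), 441--468.

\bibitem{CST} C. Campolina, E. Simonnet, S. Thalabard, Non-unique self-similar blowups in shell models: insights from dynamical systems and machine-learning, arXiv:2501.07377.

\bibitem{CCMV} A. Celani, M. Cencini, A. Mazzino, M. Vergassola, Active and passive fields face to face, \emph{New J. Phys.} 6 (2004), 72.

\bibitem{DDG} I. Daumont, T. Dombre, J.-L. Gilson, Instanton calculus in shell models of turbulence, \emph{Phys. Rev. E} 62 (2000), 3592--3610.

\bibitem{DG} T. Dombre, J.-L. Gilson, Intermittency, chaos and singular fluctuations in the mixed Obukhov--Novikov shell model of turbulence, \emph{Physica D} 111 (1998), 265--287.

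\bibitem{EMS} W. E, J. C. Mattingly, Ya. Sinai, Gibbsian dynamics and ergodicity for the stochastically forced Navier--Stokes equation, \emph{Comm. Math. Phys.} 224 (2001), 83--106.

\bibitem{FGV} S. Friedlander, N. Glatt-Holtz, V. Vicol, Inviscid limits for a stochastically forced shell model of turbulent flow, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 52 (2016), 1217--1247.

\bibitem{Frisch} U. Frisch, \emph{Turbulence: The Legacy of A. N. Kolmogorov}, Cambridge University Press, 1995.

\bibitem{GD} J.-L. Gilson, T. Dombre, Towards a two-fluid picture of intermittency in shell models of turbulence, \emph{Phys. Rev. Lett.} 79 (1997), 5002--5005.

\bibitem{Gledzer} E. B. Gledzer, System of hydrodynamic type admitting two quadratic integrals of motion, \emph{Sov. Phys. Dokl.} 18 (1973), 216--217.

\bibitem{Hairer} M. Hairer, Exponential mixing properties of stochastic PDEs through asymptotic coupling, \emph{Probab. Theory Related Fields} 124 (2002), 345--380.

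\bibitem{JPV} M. H. Jensen, G. Paladin, A. Vulpiani, Intermittency in a cascade model for three-dimensional turbulence, \emph{Phys. Rev. A} 43 (1991), 798--805.

\bibitem{Kim} T. Kim, Finite-time blowup in the inviscid GOY and Sabra models, arXiv:2611.32870.

\bibitem{Lvov} V. S. L'vov, Quasi-solitons and asymptotic multiscaling in shell models of turbulence, arXiv:nlin/0105015.

\bibitem{Sabra} V. S. L'vov, E. Podivilov, A. Pomyalov, I. Procaccia, D. Vandembroucq, Improved shell model of turbulence, \emph{Phys. Rev. E} 58 (1998), 1811--1822.

\bibitem{M12} A. A. Mailybaev, Renormalization and universality of blowup in hydrodynamic flows, arXiv:1201.1631.

\bibitem{M13} A. A. Mailybaev, Blowup as a driving mechanism of turbulence in shell models, arXiv:1303.0386.

\bibitem{M21} A. A. Mailybaev, Solvable intermittent shell model of turbulence, \emph{Comm. Math. Phys.} 388 (2021), 469--478.

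\bibitem{M26} A. A. Mailybaev, First-principles perturbative theory of anomalous scaling in a stochastic shell model of turbulence, arXiv:2608.25167.

\bibitem{MT} A. A. Mailybaev, S. Thalabard, Perturbative anomalous exponents from Kolmogorov multipliers, arXiv:2605.26359.

\bibitem{YO} M. Yamada, K. Ohkitani, Lyapunov spectrum of a chaotic model of three-dimensional turbulence, \emph{J. Phys. Soc. Japan} 56 (1987), 4210--4213.

\end{thebibliography}
\end{document}
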